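\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\hnu}{\widehat\nu}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Pairs of real-analytic diffeomorphisms]{Expansion on average and stable ergodicity for pairs of real-analytic diffeomorphisms}
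\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected real-analytic manifold of dimension at least two, with an analytic volume form. We show that the pairs of volume preserving real-analytic diffeomorphisms of $M$ which are expanding on average in every dimension form an open and dense set for the analytic topology. This proves the real-analytic version of a conjecture of Dolgopyat and Krikorian, with the smallest possible number of generators. These pairs are stably ergodic and have a spectral gap on $L^2$. The main step is an absolute continuity theorem for invariant measures with vanishing Lyapunov exponents.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

By KAM theory, a volume preserving diffeomorphism can fail to be ergodic, and can have zero Lyapunov exponents on a set of positive volume, in a way that survives all smooth perturbations. No such phenomenon is expected when two diffeomorphisms are composed at random, since they should have no invariant structure in common. We confirm this expectation for real-analytic maps.

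\subsection{Prior results on expansion on average}

A random product of diffeomorphisms is expanding on average if every tangent vector has positive expected logarithmic growth at some fixed time. The condition has its origin in Furstenberg's work on products of matrices \cite{Fu}. Dolgopyat and Krikorian \cite{DK} used it to prove stable ergodicity for random rotations of even dimensional spheres, and conjectured that it is generic. In the form recorded by DeWitt and Dolgopyat \cite[\S1.2.3]{DD}, the conjecture asserts that the expanding on average \emph{pairs} are open and dense in $\Diff^r_{\vol}(M)^2$, for each closed manifold $M$ and each regularity class $r$.

The condition has strong consequences. On surfaces, Chung \cite{Ch} combined it with the measure rigidity theorem of Brown and Rodriguez Hertz \cite{BRH} to classify stationary measures and orbit closures. In any dimension, expansion of hyperplanes gives an essential spectral gap \cite{DD}, and related hypotheses give ergodicity \cite{DDZ}, measure rigidity \cite{BEFRH} and equidistribution \cite{BZ}.

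Less is available about its density. Potrie \cite{Po}, on the $2$-torus, and Elliott Smith \cite{ES}, in all dimensions, found expanding on average measures supported in any given open set of conservative diffeomorphisms. Their constructions do not bound the number of generators. For tuples of fixed length there are results near isometries \cite{DK,DD,DDZ}, on stable transitivity \cite{Zh}, and on the exponents of volume for tuples already known to be ergodic \cite{BM}.

\subsection{Overview of new results}

We prove the conjecture for two real-analytic generators, on every manifold of dimension at least two, with density in the analytic topology. In this topology a map cannot be changed near one point of an orbit and left alone near the others. We use instead interpolation polynomials along trajectories, in the manner of Kaloshin and Hunt \cite{KH}. The price is that one point out of $n$ can be moved only by an amount exponentially small in $n$.

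The main task is to exclude invariant measures whose exponents all vanish. Such a measure depends on the perturbation in an uncontrolled way and might have small dimension. The $2^n$ words of length $n$ in $f$ and $g$ are too few to pay for the interpolation. We therefore use the words
\[
f^{i_n}\circ g\circ\cdots\circ f^{i_1}\circ g,\qquad 1\le i_1,\dots,i_n\le R,
\]
and perturb only $g$. There are $R^n$ of them, while the exponential rate of the interpolation loss is bounded in terms of the logarithmic energy of the measure, independently of $R$. For large $R$, a second moment estimate shows that every invariant lift of the measure to a Grassmannian bundle, or to the bundle of conformal structures, is absolutely continuous (Section \ref{s.ac}). On the other hand, the invariance principle provides a singular lift.

The splitting of a second moment into independent pairs of words and rare degenerate pairs is Tsujii's scheme \cite{Ts}, which Brown, Lee, Obata and Ruan \cite{BLOR} adapted to stationary measures. Here the rarity of degenerate pairs and the finiteness of the energy come from a weak Diophantine property, which we prove using Stallings foldings \cite{St} (Section \ref{s.dio}). Measures with a positive exponent are treated by transversality in the parameter, in the tradition of \cite{PS,Ts} (Section \ref{s.trans}).

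\subsection{Setting and statement of the main theorem}\label{ss.setting}

Let $M$ be a closed connected real-analytic manifold of dimension $d\ge2$. Let $\Omega$ be a real-analytic volume form and $\vol$ the associated probability measure. For a diffeomorphism $h$ and a $k$-plane $V\in\Gr_k(TM)$, write $J(h,V)$ for the factor by which $Dh$ multiplies the $k$-dimensional Riemannian volume on $V$.

\begin{dfn}
A finitely supported probability measure $\mu$ on $\Diff^1(M)$ is \emph{expanding on average in dimension $k$} if there is $N\ge1$ such that
\[
\int\log J(h,V)\,d\mu^{*N}(h)>0\qquad\text{for every }V\in\Gr_k(TM).
\]
A pair $(f,g)$ is \emph{totally expanding} if both $\frac12(\delta_f+\delta_g)$ and $\frac12(\delta_{f^{-1}}+\delta_{g^{-1}})$ are expanding on average in every dimension $1\le k\le d-1$.
\end{dfn}

We give the group $\Diff^\omega_{\vol}(M)$ of volume preserving real-analytic diffeomorphisms its usual inductive limit topology. It is finer than the $C^\infty$ topology, and a sequence converges in it if the holomorphic extensions converge uniformly on some complex neighborhood of $M$.

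\begin{ltheorem}\label{t.main}
The totally expanding pairs are open and dense in $\Diff^\omega_{\vol}(M)^2$ for the analytic topology.
\end{ltheorem}

Density follows from an almost sure statement about a random perturbation, which we now describe. By \cite{Gra} we may assume that $M$ is an analytic submanifold of a Euclidean space, contained in the ball of radius $1/2$ about the origin. To each monomial form $\zeta=x^\alpha dx_{i_1}\wedge\dots\wedge dx_{i_{d-2}}$ we associate the divergence free vector field $Y$ on $M$ defined by
\[
\iota_Y\Omega=K_0^{-|\alpha|-1}\,d\zeta|_M .
\]
Enumerate these fields as $Y_1,Y_2,\dots$. They extend holomorphically to a common complex neighborhood of $M$. We fix $K_0$ so large that the sum of their supremum norms there is at most $1$, and put $X(t)=\sum_it_iY_i$ for bounded sequences $t$.

Let $t^a_{j,i}$ and $t^b_{j,i}$, for $j\ge j_0$ and $i\ge1$, be independent random variables with a common $C^\infty$ density supported in $[-1,1]$. Let $h^s_j$ be the time one map of $e^{-j}X(t^s_j)$, where $s=a,b$. Given $f_0,g_0\in\Diff^\omega_{\vol}(M)$, set
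\begin{equation}\label{e.pert}
f=f_0\circ h^a_{j_0}\circ h^a_{j_0+1}\circ\cdots,\qquad
g=g_0\circ h^b_{j_0}\circ h^b_{j_0+1}\circ\cdots .
\end{equation}
We always take $j_0$ large. Then the two infinite compositions converge on a fixed complex neighborhood of $M$, and their limits are within $O(e^{-j_0})$ of the identity there. So $f,g\in\Diff^\omega_{\vol}(M)$.

\begin{ltheorem}\label{t.as}
For every $f_0,g_0\in\Diff^\omega_{\vol}(M)$, the pair \eqref{e.pert} is almost surely totally expanding.
\end{ltheorem}

Together with results of \cite{DD} and \cite{BZ}, these theorems have the following consequences.

\begin{cor}\label{c.erg}
For an open and dense set of pairs in $\Diff^\omega_{\vol}(M)^2$, every sufficiently $C^1$-close pair $(f,g)\in\Diff^\infty_{\vol}(M)^2$ acts ergodically on $(M,\vol)$, and the operator $\varphi\mapsto\frac12(\varphi\circ f+\varphi\circ g)$ has spectral radius less than $1$ on the functions of mean zero in $L^2(\vol)$.
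\end{cor}

\begin{cor}\label{c.surf}
Let $d=2$, and let $\mu=\frac12(\delta_f+\delta_g)$ with $(f,g)$ as in \eqref{e.pert}. Almost surely, $\mu^{*n}*\delta_x\to\vol$ for every $x\in M$. In particular $\vol$ is the only $\mu$-stationary measure and every orbit is dense.
\end{cor}

\section{Preliminaries}

\subsection{Random walks and stationary measures}

Let $F$ be the free group on $a,b$. A pair $(f,g)$ defines a homomorphism $w\mapsto f_w$ with $f_a=f$ and $f_b=g$. The rightmost letter of a word acts first. For $R\ge2$ let
\[
S_R=\{ab,a^2b,\dots,a^Rb\}.
\]
Let $\cS$ be the countable family consisting of $\{a,b\}$, the sets $S_R$, and the inverses of these sets. Each $S\in\cS$ generates $F$ as a group. Products of its elements involve no cancellation, and distinct sequences have distinct products.

Let $\mu_S$ be the law of $f_s$ for $s$ uniform in $S$. For $\omega=(s_1,s_2,\dots)$ and $x\in M$ we write
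\[
f^n_\omega=f_{s_n}\circ\dots\circ f_{s_1},\qquad x_n=f^n_\omega(x).
\]
We denote by $\PP$ the uniform product measure on sequences. The words ``almost surely'' always refer to the parameters in \eqref{e.pert}, whose expectation is denoted by $\mathbf E$.

All measures on $M$ and on bundles over $M$ are probability measures. \emph{Invariant} means invariant under both $f$ and $g$. An ergodic invariant measure is an ergodic $\mu_S$-stationary measure for each $S\in\cS$. An ergodic $\mu_S$-stationary measure has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$, whose sum is zero. For a $\mu_S$-stationary measure $\hnu$ on $\Gr_k(TM)$, put
\[
\cJ_S(\hnu)=\iint\log J(h,V)\,d\mu_S(h)\,d\hnu(V).
\]

\begin{lem}\label{l.crit}
If $\cJ_S(\hnu)>0$ for every ergodic $\mu_S$-stationary measure $\hnu$ on $\Gr_k(TM)$, then $\mu_S$ is expanding on average in dimension $k$.
\end{lem}

\begin{proof}
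Otherwise, for each $N$ there is $V_N$ with $\int\log J(h,V_N)\,d\mu_S^{*N}\le0$. A limit point of $\frac1N\sum_{n<N}\mu_S^{*n}*\delta_{V_N}$ is stationary and has $\cJ_S\le0$. The same is then true of one of its ergodic components.
\end{proof}

\subsection{Vanishing exponents}

A \emph{model bundle} $B$ is either $\Gr_k(TM)$ with $1\le k\le d-1$, or the bundle of conformal structures on $TM$. It is an open subset of a compact bundle $\overline B$, namely $B$ itself or the projectivization of $\mathrm{Sym}^2T^*M$. A diffeomorphism $h$ has a natural lift $\widehat h$ to $\overline B$. The fibers of $B$ have positive dimension, and $\mathrm{SL}(d,\RR)$ is transitive on them.

We use the invariance principle in the following form \cite{Cr,AV}. If a stationary measure for finitely many smooth diffeomorphisms of a closed manifold has no negative Lyapunov exponent, then it is invariant under each of them. The next lemma is a standard consequence.

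\begin{lem}\label{l.ip}
Let $\nu$ be an ergodic $\mu_S$-stationary measure whose exponents vanish. Then $\nu$ is invariant, and it is the projection of an invariant measure $\hnu$ on a model bundle whose conditional measures on the fibers are finitely supported. In particular $\hnu$ is singular.
\end{lem}

\begin{proof}
Take a stationary lift of $\nu$ to $\Gr_1(TM)$. The derivative of the lifted maps is block triangular, and both diagonal blocks have zero exponents. So the lift is invariant, and its conditional measures $\nu_x$ are equivariant.

Let $k$ be the least dimension of a subspace of $T_xM$ charged by $\nu_x$. It is almost everywhere constant. If $k<d$, the $k$-planes of maximal $\nu_x$-measure form a finite equivariant set, on which we put the uniform measure. If $k=d$, the function $q\mapsto\int\log(q(v)/|v|^2)\,d\nu_x(v)$ has a unique minimum on the positive definite quadratic forms of determinant one with respect to $\Omega$ (see \cite{AMR}). The minimum is a measurable equivariant conformal structure.
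\end{proof}

\subsection{Other notations}\label{ss.not}

\begin{enumerate}
\item Distances are Euclidean, so $|x-y|\le1$ on $M$. Unless we say otherwise, $C$ denotes constants depending only on $M$, $f_0$, $g_0$ and the choices made in Section \ref{ss.setting}. For each $r$, all partial compositions in \eqref{e.pert} and their inverses are uniformly bounded in $C^r$.

\item To \emph{freeze all but the $j$-th block of $g$} is to condition on all parameters other than $t=t^b_j$, which ranges over the cube $[-1,1]^{\mathbb N}$. We then write
\[
g^t=G\circ\exp(\sigma X(t))\circ H,\qquad \sigma=e^{-j}.
\]
The derivatives of $g^t(x)$ of any given order in $(x,\sigma t)$ are uniformly bounded, where $t$ carries the supremum norm. To first order in $s$, the map $g^{sc}$ equals $g^0\circ\exp(s\sigma H^*X(c))$. The same applies to $f$.

\item A word in $a^{\pm1},b^{\pm1}$ and a starting point determine a \emph{path}, with one \emph{step} for each letter. A step has \emph{type} $a$ or $b$. Its \emph{site} is its initial point if the letter is $a$ or $b$, and its final point if the letter is $a^{-1}$ or $b^{-1}$. Thus the site is the point at which $f$ or $g$ is evaluated. Given finitely many paths, the \emph{cost} of a step with site $z$ is
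\[
\sum_{z'}\log\frac{e}{|z-z'|}\in[0,\infty],
\]
where $z'$ runs over the sites of all other steps of the same type in these paths. If a step has cost at most $T$ and all sites are moved by at most $e^{-T}/4$, then its new cost is at most $2T$.
\end{enumerate}

\section{Preparatory lemmas}

\subsection{Interpolation}

\begin{lem}\label{l.interp}
Let $H$ be as in Section \ref{ss.not}. Let $T\ge1$, and let $z,z_1,\dots,z_k\in M$ satisfy $\sum_i\log(e/|z-z_i|)\le T$. Let $\eta$ be a $1$-jet of a vector field at $z$, with zero divergence at $z$. Then there is a finitely supported sequence $c$, with $\|c\|_{\ell^1}\le e^{CT}|\eta|$, such that $H^*X(c)$ has $1$-jet $\eta$ at $z$ and zero $1$-jet at every $z_i$.
\end{lem}

\begin{proof}
Applying $H$ to the data changes $T$ and $|\eta|$ by bounded factors, so we may assume that $H$ is the identity. The polynomial
\[
\Pi(x)=\prod_i\frac{|x-z_i|^4}{|z-z_i|^4}
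\]
equals $1$ at $z$ and has zero $2$-jet at each $z_i$. Its degree is at most $4T$, and the sum of the absolute values of its coefficients is at most $e^{CT}$.

Use the orthogonal projection to $T_zM$ as a chart. By the Poincar\'e lemma, $\iota_\eta\Omega$ is the exterior derivative of a $2$-jet $\zeta_0$ of a $(d-2)$-form, with $|\zeta_0|\le C|\eta|$. The quadratic Taylor polynomial of $\zeta_0/\Pi$ in this chart is the restriction to $M$ of a polynomial form $\zeta$ of degree at most two, with coefficients at most $e^{CT}|\eta|$. The field associated with $d(\Pi\zeta)$ has the required jets. Expanding $\Pi\zeta$ into monomials gives $c$.
\end{proof}

\subsection{Chains of graphs of rank two}

Our graphs are finite and connected, and their edges are oriented and labelled by $a$ or $b$. A graph is \emph{folded} if distinct edges with the same label have distinct initial vertices and distinct terminal vertices. A \emph{core} is a folded graph all of whose vertices have degree at least two. Its \emph{rank} is that of its fundamental group. A label preserving map between cores is locally injective, hence injective on fundamental groups. A core with a base vertex is determined by the subgroup of $F$ read along its loops \cite{St}.

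\begin{lem}\label{l.chain}
Let $\Gamma_0\to\Gamma_1\to\dots\to\Gamma_m$ be surjective label preserving maps between cores of rank two, none of them injective on vertices. If $\Gamma_0$ has at most $N$ edges, then $m\le C\sqrt N\log^2N$.
\end{lem}

\begin{proof}
Let $N_i$ be the number of edges of $\Gamma_i$, and $\ell_i$ the length of its shortest cycle. By local injectivity $\ell_{i+1}\le\ell_i$. In case of equality, a shortest cycle is mapped to a shortest cycle.

We claim that $N_i-N_{i+1}\ge\ell_{i+1}$. Let $G_k$ consist of the vertices and edges of $\Gamma_{i+1}$ with at least $k$ preimages. Since $\Gamma_i$ is folded, $G_k$ is a subgraph, possibly disconnected. The Euler characteristics satisfy $\chi(\Gamma_i)=\sum_{k\ge1}\chi(G_k)$ and $\chi(G_1)=\chi(\Gamma_i)$, so $\sum_{k\ge2}\chi(G_k)=0$. As $G_2$ is not empty, it cannot be a forest. It therefore has at least $\ell_{i+1}$ edges, which proves the claim.

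Hence $\ell_{i+1}\ge\sqrt N$ for at most $\sqrt N$ indices. It remains to show that $\ell_i=\ell_{i'}$ and $i<i'$ imply $i'-i\le(1+\log_22N)^2$.

Base the graphs $\Gamma_k$, $i\le k\le i'$, at the images of a vertex on a shortest cycle $c$ of $\Gamma_i$. Their fundamental groups $H_k$ increase strictly with $k$. Since $c$ is a simple cycle in each graph, suitable spanning trees give bases $\{c,w_k\}$ of $H_k$. Put $z=w_{i'}$, and let $\|\cdot\|$ be word length in the basis $\{c,z\}$. Then $\|w_i\|\le2N$. After multiplying on both sides by powers of $c$, we may assume that each $w_k$ begins and ends with $z^{\pm1}$.

Every nonzero power of $w_{k+1}$ also begins and ends with $z^{\pm1}$, and is at least as long as $w_{k+1}$. So there is no cancellation between syllables when $w_k$ is written as a reduced word in $c$ and $w_{k+1}$. Thus $\|w_k\|\ge\|w_{k+1}\|$, and either $\|w_k\|\ge2\|w_{k+1}\|$, or $w_k=w_{k+1}^p$ with $|p|\ge2$. The first alternative occurs at most $\log_22N$ times. The second occurs at most $\log_22N$ times in a row, because a nontrivial $p$-th power has length at least $|p|$.
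\end{proof}

\section{A Diophantine property}\label{s.dio}

\subsection{Approximate common fixed points}

\begin{lem}\label{l.two}
There is a constant $K_2$ such that, almost surely, the following holds for all large integers $T$. Let $u,v$ be words of length at most $T$, and let $x\in M$. Suppose that, in the pair of paths from $x$ given by $u$ and $v$, each path has a step of cost at most $T$. Then $\max(|f_ux-x|,|f_vx-x|)>e^{-K_2T}$.
\end{lem}

\begin{proof}
Let $j=K_1T$, $\sigma=e^{-j}$ and $\rho=e^{-K_2T}$, where $1\ll K_1\ll K_2$ are integers. Freeze all but the $j$-th blocks of $f$ and $g$, and let $t$ denote these two blocks. Fix $u,v$ and a point $x$ of a $\rho$-net in $M$. Put $\Psi(t)=(f^t_ux,f^t_vx)$.

Suppose that the conclusion fails for some $t$, at a point within $\rho$ of $x$. Then
\begin{equation}\label{e.close}
|\Psi(t)-(x,x)|\le e^{CT}\rho .
\end{equation}
Passing to the point $x$ and the parameter $0$ moves the paths by at most $e^{CT}\sigma$. So $\Psi$ takes its values in one chart, and each path from $x$ for the parameter $0$ has a step of cost at most $2T$. These last two properties depend only on the frozen variables. We assume them and bound the probability of \eqref{e.close}.

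By Lemma \ref{l.interp}, each coordinate vector of $\RR^{2d}$ equals $D\Psi(0)c$ for some $c$ with $\|c\|_{\ell^1}\le e^{CT}/\sigma$. By multilinearity of the determinant, there are $2d$ coordinates of $t$ for which the minor of $D\Psi(0)$ has modulus at least $(\sigma e^{-CT})^{2d}$. On the cube we have $\|D\Psi\|\le e^{CT}\sigma$ and $\|D^2\Psi\|\le e^{CT}\sigma^2$. Thus the selected square matrix has an inverse of norm at most $e^{CT}/\sigma$. If $K_1$ is large, it follows that $|\Psi(t)-\Psi(t')|\ge\sigma^2|t-t'|$ whenever $t$ and $t'$ differ only in the selected coordinates.

So \eqref{e.close} has probability at most $(e^{CT}\rho\sigma^{-2})^{2d}$. Summing over $u$, $v$ and $x$ gives $e^{CT}\sigma^{-4d}\rho^d$. For large $K_2$ this is summable in $T$, and the Borel--Cantelli lemma applies.
\end{proof}

We now remove the assumption on costs. Put $\rho_L=\exp(-\exp L^{2/3})$. What matters about this scale is that $\log(1/\rho_L)$ is subexponential in $L$.

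\begin{prop}\label{p.girth}
Almost surely, for all large $L$ and all $x\in M$, any two elements of $F$ of length at most $L$ which move $x$ by at most $\rho_L$ commute.
\end{prop}

\begin{proof}
A \emph{$\rho$-realization} of a labelled graph assigns a point $x_p\in M$ to each vertex $p$, in such a way that $|f_sx_p-x_q|\le\rho$ for each edge from $p$ to $q$ with label $s$. A fold identifies two vertices whose points are within $C\rho$ of each other, and we keep either point. So completely folding a graph with at most $2L$ edges turns a $\rho$-realization into an $e^{CL}\rho$-realization.

Suppose that $u,v$ violate the statement. Fold the wedge of two loops labelled $u$ and $v$, and remove hanging trees. We obtain a core of rank two, with at most $2L$ edges, and a $\rho_L^{1/2}$-realization of it.

\begin{claim}
Let $L$ be large and $\rho\le e^{-L^4}$. In a $\rho$-realization of a core $\Gamma$ of rank two with at most $2L$ edges, there are distinct vertices $p,q$ with $|x_p-x_q|\le r:=\rho^{1/L^2}$.
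\end{claim}

Assume the contrary. Choose a base vertex and a spanning tree, and consider the two fundamental loops, which have length at most $4L$. The corresponding true paths stay within $e^{CL}\rho$ of the realization. Each of the two edges outside the tree is crossed exactly once, one by each loop. Since $\Gamma$ is folded, all other edges with the same label have different initial vertices. So these two steps have cost at most $T=\lceil8L\log(2e/r)\rceil$. Now $T\le CL^{-1}\log(1/\rho)$, whence $e^{CL}\rho\le e^{-K_2T}$. This contradicts Lemma \ref{l.two} and proves the claim.

Identify $p$ with $q$ and fold. This gives a surjection $\Gamma\to\Gamma'$ onto a core of rank two or three, and a $\rho^{1/L^3}$-realization of $\Gamma'$. If the rank is two, replace $\Gamma$ by $\Gamma'$. If it is three, then $\Gamma'$ is a union of at most six arcs joining vertices of degree at least three. Delete the interior of a longest arc. What remains contains a core of rank two, with at most $5/6$ as many edges as $\Gamma$, and we replace $\Gamma$ by this core.

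The procedure can be repeated as long as $\rho\le e^{-L^4}$. Rank three occurs at most $C\log L$ times. By Lemma \ref{l.chain}, there are therefore at most $C\sqrt L\log^3L$ repetitions in all. Each divides $\log(1/\rho)$ by $L^3$, so at the end
\[
\log(1/\rho)\ge\tfrac12\exp\bigl(L^{2/3}-C\sqrt L\log^4L\bigr)\ge L^4 .
\]
The procedure can then be repeated once more, a contradiction.
\end{proof}

\subsection{Non-concentration}

For the rest of this section we fix a pair satisfying Proposition \ref{p.girth}. Put $r_L=\exp(-\exp L^{3/4})$. The passage from commutation to non-concentration is a familiar one; compare \cite{BG}.

\begin{lem}\label{l.nc}
Let $S\in\cS$, and let $L$ be large in terms of $S$ and the pair. Let $x,y\in M$, $n\ge L$ and $0\le i<n$. Conditionally on $s_1,\dots,s_{n-L}$, each of the events
\[
|x_n-y|\le r_L,\qquad |x_n-x_i|\le r_L
\]
has $\PP$-probability at most $|S|^{-L/2}$.
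\end{lem}

\begin{proof}
When $i\le n-L$, the second event is a case of the first. So we may assume $n=L$. Let $L'$ be $2L$ times the maximal length of an element of $S$. Let $Z$ be the set of elements of length at most $L'$ which move $x$ by at most $\rho_{L'}$. By Proposition \ref{p.girth}, $Z$ lies in a cyclic subgroup, so $|Z|\le2L'+1$. Note that $e^{CL'}r_L\le\rho_{L'}$ for large $L$.

If $w,w'\in S^L$ both send $x$ to within $r_L$ of $y$, then $w^{-1}w'\in Z$. So the first event contains at most $2L'+1$ words.

If $w=w_2w_1$, with $w_1\in S^i$, belongs to the second event, then $z=w_1^{-1}w_2w_1$ is a nontrivial element of $Z$. The word $w_2$ is a cyclically reduced conjugate of $z$, which leaves at most $L'$ choices for it once $z$ is given. Then $w_1$ is determined up to an element of length at most $L'$ in the centralizer of $z$, which is cyclic. So the second event contains at most $(2L'+1)^3$ of the $|S|^L$ words.
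\end{proof}

By stationarity, an invariant measure $\nu$ satisfies $\nu(B(y,r_L))\le2^{-L/2}$ for all $y$ and all large $L$. Since $\sum_L2^{-L/2}\log(e/r_{L+1})<\infty$, we obtain
\begin{equation}\label{e.energy}
I(\nu):=\iint\log\frac e{|x-y|}\,d\nu(x)\,d\nu(y)<\infty .
\end{equation}

\subsection{Separated families of words}

For $\omega\in S_R^n$, the sites of type $b$ in the path from $x$ are $x_0,\dots,x_{n-1}$.

\begin{dfn}
A set $\cW\subset S_R^n$ is \emph{$A$-separated at $x$} if, for any two distinct elements of $\cW$, the pair of paths from $x$ has a step of type $b$ with cost at most $An$.
\end{dfn}

The point of the next proposition is that $A$ does not depend on $R$.

\begin{prop}\label{p.code}
For each ergodic invariant measure $\nu$ there is an integer $A\ge1$ with the following property. For every $R\ge2$, for $\nu$-almost every $x$ and for all large $n$, any subset of $S_R^n$ with at least $\frac34R^n$ elements contains a set with at least $R^{n/20}$ elements which is $A$-separated at $x$.
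\end{prop}

\begin{proof}
Put $L_n=\lceil5\log_2n\rceil$. For large $n$ we have $r_{L_n}\ge e^{-n}$.

\emph{Step 1: the energy of one path.} Define
\[
U_n(y,z)=\log\frac{e}{\max(|y-z|,e^{-n}/2)}\le n+2,\qquad
E_n(\omega)=\frac1{n^2}\sum_{i,k<n}U_n(x_i,x_k).
\]
We estimate the $\PP$-mean of $E_n$. The diagonal contributes $1+o(1)$, and the terms with $i,k<L_n$ contribute $o(1)$. Fix a large $L_*$. For the remaining terms, Lemma \ref{l.nc} shows that the integral of $U_n(x_i,x_k)$ over the event $|x_i-x_k|\le r_{L_*}$ is at most
\[
\sum_{L\ge L_*}2^{-L/2}\log(e/r_{L+1})+(n+2)2^{-L_n/2}.
\]
Outside this event, $U_n$ is bounded by the continuous kernel $\log(e/\max(|y-z|,r_{L_*}))$. For $\nu$-almost every $x$, the empirical measures of almost every trajectory converge to $\nu$. Letting $n\to\infty$ and then $L_*\to\infty$, we get $\limsup\int E_n\,d\PP\le I(\nu)+1$. So for large $n$, at least $\frac34R^n$ words satisfy
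\begin{equation}\label{e.En}
E_n(\omega)\le4I(\nu)+8 .
\end{equation}

\emph{Step 2: isolated sites.} Take two independent words, and list their $2n$ sites of type $b$ in the order $x_0,\dots,x_{n-1},x'_0,\dots,x'_{n-1}$. Call an entry \emph{bad} if it lies within $e^{-n}$ of an earlier entry. Disregard for the moment the first $L_n$ entries of each word. By Lemma \ref{l.nc}, conditionally on the choices that determine the list up to $L_n$ places earlier, an entry is bad with probability at most $2nR^{-L_n/2}\le R^{-L_n/4}$.

If at least $n/4$ of these entries are bad, then at least $n/(4L_n)$ bad entries have positions in a single residue class modulo $L_n$. By successive conditioning, this has probability at most
\[
L_n\,2^{2n/L_n+1}R^{-n/16}\le R^{-n/17}.
\]
Call such pairs of words \emph{exceptional}. Any other pair has at most $n/3$ bad entries in all. The entries which are not bad are pairwise more than $e^{-n}$ apart, so each bad entry is within $e^{-n}/2$ of at most one of them. Therefore at least $n$ entries are at distance more than $e^{-n}/2$ from all other entries. We call these \emph{isolated}.

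\emph{Step 3: selection.} Partition the ambient space into cubes of diameter $r$. For any finite list of points, the number of ordered pairs at distance at most $r$ is comparable to the sum of the squares of the occupation numbers of the cubes. Hence the number for the union of two lists is at most $C$ times the sum of the numbers for the two lists. Moreover
\[
U_n(y,z)=1+\int_{e^{-n}/2}^1\mathbf 1_{|y-z|\le r}\,\frac{dr}r .
\]
So if both words satisfy \eqref{e.En}, the sum of $U_n$ over all pairs of entries of the joint list is at most $An^2$, where $A=\lceil C(I(\nu)+1)\rceil$. If in addition the pair is not exceptional, one of its isolated entries has cost at most $An$.

The given subset contains at least $R^n/2$ words satisfying \eqref{e.En}. Join two of them if they form an exceptional pair in some order. The resulting graph has average degree at most $4R^{n-n/17}$. By Tur\'an's theorem it has an independent set with at least $R^{n/20}$ elements.
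\end{proof}

\section{Absolute continuity of invariant measures}\label{s.ac}

In this section we prove the following result.

\begin{prop}\label{p.ac}
Almost surely, for every ergodic invariant measure $\nu$ there is $R\ge2$ with the following property. If the exponents of $\nu$ for $\mu_{S_R}$ vanish, then every invariant measure on a model bundle which projects to $\nu$ is absolutely continuous.
\end{prop}

\subsection{Standing assumptions and notation I}

Say that $\omega\in S_R^n$ is \emph{$\kappa$-tame at $x$} if
\[
\bigl\|\bigl(D(f_{s_k}\circ\dots\circ f_{s_{i+1}})(x_i)\bigr)^{\pm1}\bigr\|\le e^{\kappa n}\qquad(0\le i<k\le n).
\]

\begin{lem}\label{l.tame}
For every $m$ there is $K$, independent of $R$, such that the following holds for $n\ge n_0(m,R)$. Freeze all but one block of $g$, with $\sigma\le e^{-Kn}$. Let $\omega$ be $\kappa$-tame at $x$ for some $t$, where $\kappa\in\{1,2\}$, and let $|x'-x|\le e^{-Kn}$. Then $\omega$ is $(\kappa+1)$-tame at $x'$ for all $t'$ in the cube. Along the corresponding paths, the maps $f_{s_k}\circ\dots\circ f_{s_{i+1}}$, their inverses, and their lifts to $\overline B$ have derivatives of order at most $m+2$, in space and in $\sigma t'$, bounded by $e^{Kn}$.
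\end{lem}

\begin{proof}
By the chain rule, a derivative of order at most $m+3$ of such a composition, or of its inverse, is a sum of at most $n^{C_m}$ products of at most $C_m$ factors. Each factor is either the differential of a partial composition or of its inverse, or a derivative of a single map $f_s^{\pm1}$. Factors of the second kind are bounded in terms of $m$ and $R$. So wherever $\omega$ is $3$-tame, all the derivatives in the statement are at most $e^{K'n}$, with $K'=K'(m)$, once $n$ is large.

Join $(x,t)$ to $(x',t')$ by a short arc. As long as $\omega$ remains $(\kappa+1)$-tame along the arc, the norms in the definition of tameness change by at most $Ce^{2K'n}(|x-x'|+\sigma)$. This is less than $1$ if $K=2K'+1$. By continuity, tameness persists along the whole arc.
\end{proof}

Fix an integer $A\ge1$ and a model bundle $B$, of dimension $D$. Fix a chart identifying a compact subset of $B$ with the closed ball of radius $2$ in $\RR^D$. Fourier transforms are taken in this chart. Put $P=3D+5$. We choose constants in the following order.
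\begin{enumerate}
\item The integer $m$ is large in terms of $d$, and $K$ is given by Lemma \ref{l.tame}.
\item The integer $K_3$ is large in terms of $A$ and $K$, and $\sigma=\sigma_n=e^{-K_3n}$. All factors of the form $e^{C(A+K)n}$ below are then at most $\sigma^{-1/10}$.
\item $R=R(A)=\lceil e^{20mK_3}\rceil$, so that $R^{-n/20}\le\sigma^m$.
\end{enumerate}
These choices do not depend on the bundle or the chart. Multiplicative constants in the rest of this section may depend on all the data except $n$.

\subsection{A second moment estimate}

\begin{lem}\label{l.fourier}
Almost surely, the following holds for all large $n$. Let $p_*$ be a point of the unit ball of the chart, lying over $x\in M$. Suppose that some $\cW\subset S_R^n$ with $|\cW|\ge R^{n/20}$ is $A$-separated at $x$ and consists of words which are $1$-tame at $x$. Then there is a function $0\le\psi\le1$, supported in the chart and equal to $1$ on $B(p_*,\sigma^{1/2}/4)$, such that every invariant measure $\hnu$ on $B$ satisfies
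\begin{equation}\label{e.fourier}
\Bigl|\int\psi(p)e^{i\xi\cdot p}\,d\hnu(p)\Bigr|\le\sigma^{PD+1}
\qquad\text{for }\sigma^{-3}\le|\xi|\le\sigma^{-P}.
\end{equation}
\end{lem}

\begin{proof}
Freeze all but the block of $g$ with index $j=K_3n$. Call a point $q$ of a $\sigma$-net in the unit ball \emph{admissible} if, for the pair $(f,g^0)$, there is a set of at least $R^{n/20}$ words which is $2A$-separated at the base point of $q$ and consists of words $2$-tame there. For each admissible $q$, let $\cW_q$ be the first such set in some fixed ordering. These objects do not depend on $t$. By Lemma \ref{l.tame}, if $p_*$ satisfies the hypothesis for some $t$, then a net point within $\sigma$ of $p_*$ is admissible.

Fix an admissible $q$. Let $\psi(p)=\psi_0((p-q)/\sigma^{1/2})$, where $\psi_0$ is a fixed bump function supported in the unit ball and equal to $1$ on the ball of radius $1/2$. For $p\in\overline B$, let $p_\omega(t)$ be the preimage of $p$ under the lift of $f^n_\omega$ for the parameter $t$. Put
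\[
Q(p,\xi)=\frac1{|\cW_q|}\sum_{\omega\in\cW_q}\psi(p_\omega(t))\,e^{i\xi\cdot p_\omega(t)} .
\]
For every invariant $\hnu$, the integral in \eqref{e.fourier} equals $\int Q(p,\xi)\,d\hnu(p)$. It therefore suffices to bound $Q$ uniformly, a problem in which the measure no longer appears. We claim that for fixed $p$, and $|\xi|\ge\sigma^{-3}$,
\begin{equation}\label{e.second}
\mathbf E|Q(p,\xi)|^2\le C\sigma^m .
\end{equation}

The diagonal terms contribute at most $1/|\cW_q|\le\sigma^m$. For $\omega\ne\omega'$ we must estimate
\begin{equation}\label{e.osc}
\mathbf E\bigl[\psi(p_\omega(t))\,\psi(p_{\omega'}(t))\,e^{i\Theta(t)}\bigr],
\qquad\Theta(t)=\xi\cdot\bigl(p_\omega(t)-p_{\omega'}(t)\bigr).
\end{equation}
We may assume that the integrand is nonzero for some $t$. As long as $p_\omega(t)$ is within $2\sigma^{1/2}$ of $q$, Lemma \ref{l.tame} bounds its $t$-derivatives of order $1\le k\le m+1$ by $\sigma^{k-1/10}$. The same is true for $\omega'$. Hence both points stay within $2\sigma^{1/2}$ of $q$ for all $t$, and these bounds hold on the whole cube.

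Consider, for $t=0$, the paths of $\omega$ and $\omega'$ from the base points of $p_\omega(0)$ and $p_{\omega'}(0)$. They are within $C\sigma^{2/5}$ of the paths from the base point of $q$. So one of them, say that of $\omega$, has a step of type $b$ with cost at most $4An$. Let $z$ be its site, reached at time $l$.

Given a divergence free $1$-jet $\eta$ at $z$, choose $c$ by Lemma \ref{l.interp}, with zero jets at all other sites of type $b$ of both paths. The derivative of $p_{\omega'}$ at $t=0$ in the direction $c$ vanishes. That of $p_\omega$ is $-\sigma$ times the value at $p_\omega(0)$ of the lift of the jet $(f^l_\omega)^*\eta$. Pullback by $f^l_\omega$ is an isomorphism on divergence free $1$-jets, whose inverse has norm at most $e^{CKn}$. The lifts of such jets span the tangent space of $B$, uniformly on the chart, since $\mathrm{SL}(d,\RR)$ is transitive on the fibers. We can thus find $c$ with $\|c\|_{\ell^1}\le\sigma^{-1/10}$ and $D\Theta(0)c=\sigma|\xi|$.

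It follows that some coordinate $t_i$ satisfies $|\partial_{t_i}\Theta(0)|\ge\lambda:=|\xi|\sigma^{11/10}$. The derivatives of $\Theta$ of orders $2$ to $m+1$ are at most $C|\xi|\sigma^{19/10}$. So $|\partial_{t_i}\Theta|\ge\lambda/2$ on the whole cube. The derivatives of order at most $m$ of the two cutoff factors in \eqref{e.osc} are bounded, and $t_i$ has a smooth compactly supported density. Integrating by parts $m$ times in $t_i$, we bound \eqref{e.osc} by $C\lambda^{-m}\le C\sigma^m$. This proves \eqref{e.second}.

For $|\xi|\le\sigma^{-P}$, the function $Q$ is $\sigma^{-P-1}$-Lipschitz in $(p,\xi)$. So it suffices to have $|Q|\le\frac12\sigma^{PD+1}$ on a net of triples $(q,p,\xi)$ whose cardinality is at most $\sigma^{-C_D}$, where $C_D$ depends only on $D$. By \eqref{e.second} and Chebyshev's inequality, this fails with probability at most $C\sigma^{m-2PD-2-C_D}$. If $m$ is large in terms of $d$, these probabilities are summable in $n$.
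\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition \ref{p.ac}]
Cover each model bundle by the unit balls of countably many charts. Almost surely, Proposition \ref{p.girth} holds, and Lemma \ref{l.fourier} holds for every $A$ and each of these charts. Given $\nu$, take $A$ from Proposition \ref{p.code}, and let $R=R(A)$.

Suppose that the exponents for $\mu_{S_R}$ vanish. Then for $\nu$-almost every $x$, the proportion of words in $S_R^n$ which are $1$-tame at $x$ tends to $1$. Let $\hnu$ be an invariant lift of $\nu$. By Proposition \ref{p.code}, $\hnu$-almost every point $p_*$ of the unit ball of a chart satisfies the hypothesis of Lemma \ref{l.fourier} for all large $n$. Fix such a point.

Let $\phi\ge0$ be a Schwartz function on $\RR^D$ with $\phi(0)>0$, whose Fourier transform $\widehat\phi$ is supported in the unit ball. Put $\delta_n=\sigma_n^{3D+4}$ and
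\[
u_n=\delta_n^{-D}\int\phi\bigl((p-p_*)/\delta_n\bigr)\,d\hnu(p),
\]
the integral being taken over the chart. Let $\psi$ be the function given by Lemma \ref{l.fourier} at stage $n$. Replacing $\hnu$ by $\psi\hnu$ changes $u_n$ and $u_{n+1}$ by $O(\sigma_n)$, since $\phi$ decays rapidly. By Fourier inversion,
\[
|u_{n+1}-u_n|\le C\sigma_n+C\int\bigl|\widehat\phi(\delta_{n+1}\xi)-\widehat\phi(\delta_n\xi)\bigr|\,
\Bigl|\int\psi(p)e^{i\xi\cdot p}\,d\hnu(p)\Bigr|\,d\xi .
\]
The region $|\xi|\le\sigma_n^{-3}$ contributes at most $C\delta_n\sigma_n^{-3D-3}=C\sigma_n$. For large $n$ the integrand vanishes when $|\xi|>\sigma_n^{-P}$. By \eqref{e.fourier}, the remaining region also contributes at most $C\sigma_n$.

Thus $(u_n)$ is bounded, and $\hnu$ has finite lower density at $p_*$ with respect to Lebesgue measure. A measure with this property at almost all of its points is absolutely continuous \cite[Theorem 2.12]{Ma}.
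\end{proof}

\section{Transversality of Oseledets subspaces}\label{s.trans}

\begin{prop}\label{p.trans}
Almost surely, the following holds for all $S\in\cS$ and $1\le k\le d-1$. If $\hnu$ is a $\mu_S$-stationary measure on $\Gr_k(TM)$ whose projection to $M$ is ergodic and has $\lambda_1>0$, then
\[
\cJ_S(\hnu)=\lambda_1+\dots+\lambda_k>0 .
\]
\end{prop}

We will show that it is very unlikely for one plane to contain slowly growing vectors for many different words. Trajectories now depend sensitively on the parameters. We therefore divide the parameter space into sets on which they shadow one another.

\subsection{Standing assumptions and notation II}

Fix $S\in\cS$, rational numbers $\gamma>0$ and $\theta$, and integers $1\le d_1,d_2\le d-1$. We will choose an integer $m$ in terms of these, and then a small $\eps\in(0,\gamma/10)$. The integer $\ell\ge1$ is arbitrary, and $n$ is large in terms of all the data. Put $\Lambda=e^{\eps n}$. In expressions $\Lambda^C$, the exponent does not depend on $\eps$ or $\ell$. Multiplicative constants may depend on all the data except $n$.

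Given $x\in M$ and $\omega\in S^n$, put $A_l=Df_{s_{l+1}}(x_l)$ and $A_{l,l'}=A_{l'-1}\cdots A_l$. A \emph{$\theta$-dichotomy} is a sequence of projections $\pi_l$ of $T_{x_l}M$, with $A_l\pi_l=\pi_{l+1}A_l$, such that for $0\le l\le l'\le n$
\[
\|A_{l,l'}(1-\pi_l)\|\le\ell e^{\eps l'+\theta(l'-l)},\qquad
\|A_{l,l'}^{-1}\pi_{l'}\|\le\ell e^{\eps l'-(\theta+\gamma)(l'-l)} .
\]
The problem $v_{l+1}=A_lv_l+y_l$, with boundary data $(1-\pi_0)v_0=\alpha$ and $\pi_nv_n=\beta$, has the unique solution
\begin{equation}\label{e.green}
v_l=A_{0,l}\alpha+A_{l,n}^{-1}\beta+\sum_{i<l}A_{i+1,l}(1-\pi_{i+1})y_i-\sum_{i\ge l}A_{l,i+1}^{-1}\pi_{i+1}y_i .
\end{equation}
Let $\theta'\in[\theta,\theta+\gamma]$, and weight vectors at time $l$ by $e^{-\theta'l}$. In the weighted supremum norm, the solution operator has norm at most $\Lambda^2$. By a Neumann series, the problem remains uniquely solvable, with norm at most $2\Lambda^2$, if the $A_l$ are changed by at most $\Lambda^{-3}$ and the projections are kept.

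Suppose that the trajectory has a $0$-dichotomy $\pi$ of rank $d_1$ and a $\theta$-dichotomy $\pi'$ of rank $d_2$. We work in exponential charts centered at the points $x_l$. Let $\tau$ be a change in finitely many given parameters $t^b_{j,i}$, and let $\beta\in\im\pi_n$, with $|\tau|+|\beta|\le\Lambda^{-7}$. By \eqref{e.green} and the contraction principle, the perturbed pair has a unique trajectory $(v_l)$ for the word $\omega$ such that
\[
\max_l|v_l|\le\Lambda^{-4},\qquad(1-\pi_0)v_0=0,\qquad\pi_nv_n=\beta .
\]
Let $\widetilde A_l$ be the differentials along it. Define
\[
\Phi(\tau,\beta)=v_0\in\im\pi_0,\qquad
\Psi(\tau,\beta)\in\mathrm{Hom}(\ker\pi'_0,\im\pi'_0),
\]
where the graph of $\Psi$ is $\widetilde A_{0,n}^{-1}(\ker\pi'_n)$. The perturbed linear problem for $\pi'$ shows that $\Psi$ is well defined. Both maps vanish at the origin. Differentiating the equations shows that their first and second derivatives are at most $\Lambda^C$.

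For a vector field $Z$, let $\cL_n(Z)=(\dot\Phi,\dot\Psi)$ be the first variation of these maps, at $\beta=0$, when $g$ is replaced by $g\circ\exp(sZ)$. Let $z_l$ be the site of the letter $b^{\pm1}$ in $s_{l+1}$, if there is one. It is $x_l$ for positive letters and $x_{l+1}$ for inverse letters. The variation $\dot v$ is given by \eqref{e.green} with $\alpha=\beta=0$, and with $y_l$ equal to $A_lZ(z_l)$, to $-Z(z_l)$, or to $0$, according as $s_{l+1}$ contains $b$, $b^{-1}$, or neither. Then
\begin{equation}\label{e.response}
\dot\Phi=\dot v_0,\qquad
\dot\Psi=-\sum_{l<n}A_{0,l+1}^{-1}\pi'_{l+1}\dot A_lA_{0,l}\big|_{\ker\pi'_0},
\end{equation}
where $\dot A_l$ is a bounded linear function of $\dot v_l$ and of the $1$-jet of $Z$ at $z_l$.

For $m$ words starting at the same point, we use $\Phi$, $\Psi$, $\beta$ and $\cL_n$ for the corresponding $m$-tuples. The target of $(\Phi,\Psi)$ then has dimension $m_1=m(d_1+d_2(d-d_2))$.

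\begin{dfn}
Let $V\in\Gr_{d_2}(T_xM)$. An $m$-tuple of words in $S^n$ is \emph{$\ell$-critical at $V$} if:
\begin{enumerate}
\item[(i)] each of the $m$ trajectories from $x$ has dichotomies $\pi$ and $\pi'$ as above;
\item[(ii)] for these dichotomies, and for some set $I$ of $m_1$ parameters among the $t^b_{j,i}$ with $j,i\le\ell$, the square matrix $\partial_\tau(\Phi,\Psi)(0,0)$, where $\tau\in\RR^I$, and its inverse have norm at most $\ell$;
\item[(iii)] for each of the words there is a unit vector $v\in V$ with $|A_{0,n}v|\le\ell e^{(\theta+\eps)n}$.
\end{enumerate}
\end{dfn}

\subsection{Critical tuples are unlikely}

\begin{lem}\label{l.unlikely}
If $\eps$ is small enough, then for every $\ell$ and all large $n$, any given tuple is $\ell$-critical at any given $V$ with probability at most $e^{-m\gamma n/(3d)}$.
\end{lem}

\begin{proof}
There are finitely many choices of $I$. Fix one, and condition on the parameters outside $I$. Let $\mathcal C\subset[-1,1]^I$ be the closed set of parameters for which the tuple is critical with this $I$. Define a metric $d_n$ on $[-2,2]^I$ as the maximum of the distance between two parameters and the distances between corresponding points of their $m$ trajectories from $x$. Denote its balls by $\mathcal B$. Let $\varrho=\Lambda^{-K_4}$, where $K_4$ is large but independent of $\eps$ and $\ell$. We claim that for each $t_*\in\mathcal C$,
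\begin{equation}\label{e.ratio}
\mathrm{Leb}\bigl(\mathcal C\cap\mathcal B(t_*,2\varrho)\bigr)\le
C\varrho^{-3m_1}e^{-m\gamma n/(2d)}\,\mathrm{Leb}\bigl(\mathcal B(t_*,\varrho)\bigr).
\end{equation}
Sum this over a maximal $2\varrho$-separated subset of $\mathcal C$. The balls on the right are disjoint, so $\mathrm{Leb}(\mathcal C)\le C\Lambda^{3m_1K_4}e^{-m\gamma n/(2d)}$. This gives the lemma for small $\eps$.

To prove \eqref{e.ratio}, construct $\Phi$ and $\Psi$ at $t_*$, and let $\mathcal N=\{|\tau|+|\beta|\le\Lambda^2\varrho\}$. By (ii) and the bounds on derivatives, $(\tau,\beta)\mapsto(\Phi,\Psi,\beta)$ is a diffeomorphism of $\mathcal N$ onto its image, and the image of the $\varrho^2$-ball contains the $\varrho^3$-ball. Hence $\mathcal Z=\mathcal N\cap\{\Phi=0\}$ is parametrized by $(\Psi,\beta)$, which ranges in a subset of the unit ball.

On $\mathcal Z$ the trajectories $(v_l)$ are the true trajectories of $x$. So $\tau$ determines $\beta$, and the map $(\Psi,\beta)\mapsto t_*+\tau$ is injective. Its image contains $\mathcal B(t_*,2\varrho)$, by uniqueness of $(v_l)$. It maps the $\varrho^3$-ball into $\mathcal B(t_*,\varrho)$. Its Jacobian is
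\begin{equation}\label{e.jac}
|\det\partial_\beta\Phi|\,\big/\,|\det\partial_\tau(\Phi,\Psi)| .
\end{equation}

This Jacobian is constant on $\mathcal Z$ up to a bounded factor. For the denominator this follows from (ii). For the numerator, note that for each word $\partial_\beta\Phi$ is the inverse of $\pi_n\widetilde A_{0,n}|_{\im\pi_0}$. The perturbed linear problem on $[0,l]$, with $\alpha=0$, shows that $\widetilde A_{0,l}(\im\pi_0)$ is a graph over $\im\pi_l$ of slope at most $\Lambda^C\varrho$. So the determinant is a product of $n$ factors, each equal to its value at the origin times $1+O(\Lambda^C\varrho)$.

Now let $t_*+\tau\in\mathcal C\cap\mathcal B(t_*,2\varrho)$. Consider one of the words, and the vector $v\in V$ given by (iii). The sequence $\widetilde A_{0,l}v$ solves the homogeneous perturbed problem for $\pi'$, with final datum of size at most $\Lambda^Ce^{\theta n}$. Subtract the solution with the same initial datum and zero final datum, which starts on the graph of $\Psi$. Using the weight $\theta'=\theta+\gamma$, we see that $v$ is within $\Lambda^Ce^{-\gamma n}\le e^{-\gamma n/2}$ of this graph.

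Let $(e_i)$ be an orthonormal basis of $\ker\pi'_0$. Let $\Delta(\Psi)$ be the determinant of the vectors $e_i+\Psi e_i$ together with an orthonormal basis of $V$. We have shown that $|\Delta(\Psi)|\le Ce^{-\gamma n/2}$. The polynomial $\Delta$ has degree at most $d$ and is not identically zero. Since $\|\pi'_0\|\le\ell$, compactness gives a lower bound for its supremum on the unit ball. By the Remez inequality \cite{BrG}, the set $\{|\Delta|\le\delta\}$ meets the unit ball in measure at most $C\delta^{1/d}$.

Applying this to each word, we find that the values $(\Psi,\beta)$ coming from $\mathcal C\cap\mathcal B(t_*,2\varrho)$ form a set of measure at most $Ce^{-m\gamma n/(2d)}$. Comparing with the $\varrho^3$-ball by means of \eqref{e.jac} gives \eqref{e.ratio}.
\end{proof}

\subsection{Typical tuples respond to the perturbation}

\begin{lem}\label{l.response}
Suppose that the pair satisfies Proposition \ref{p.girth}, and let $x\in M$. Almost every $m$-tuple of infinite words has the following property. If, for some $\ell$, its truncations satisfy \textup{(i)} for all $n$, then for some larger $\ell$ they satisfy \textup{(i)} and \textup{(ii)} for all large $n$.
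\end{lem}

\begin{proof}
By \eqref{e.green} and \eqref{e.response}, the component of $\cL_n(Z)$ belonging to one word has the form $\sum_iL_{n,i}(j^1Z(z_i))$, with linear maps $L_{n,i}$. A unit jet at $z_i$ contributes to $\dot v_l$ at most $Ce^{\eps l}$ if $l>i$, and at most $Ce^{\eps i-\gamma(i-l)}$ if $l\le i$. The $l$-th term of $\dot\Psi$ is at most $Ce^{(2\eps-\gamma)l}\|\dot A_l\|$. Summing over $l$, we obtain
\begin{equation}\label{e.decay}
\|L_{n,i}\|\le Ce^{-\gamma i/2}
\end{equation}
uniformly in $n$. In particular the maps $\cL_n$ are uniformly bounded for the $C^1$ norm.

For fixed $i$, the map $L_{n,i}$ is onto when restricted to divergence free jets, with a right inverse bounded independently of $n$. Indeed, the value $Z(z_i)$ determines its contribution to $\dot\Phi$ through a surjection which does not depend on $n$. If $Z(z_i)=0$, the contribution to $\dot\Psi$ is, up to sign, the block from $\ker\pi'_0$ to $\im\pi'_0$ of a fixed conjugate of $DZ(z_i)$. This block is arbitrary, even for traceless $DZ(z_i)$.

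Apply Lemma \ref{l.nc} at time $i$, with $L=\lceil8\log_2i\rceil$, and use the Borel--Cantelli lemma. For almost every tuple and all large $i$, each point of index $i$ is at distance more than $e^{-\sqrt i}$ from all other points of index at most $i$ on the $m$ trajectories. On each trajectory, choose one site of type $b$ with such a large index.

For large $n_1$, the balls of radius $\frac12e^{-\sqrt{n_1}}$ about the chosen sites are disjoint, and contain no other point of index at most $n_1$. Divergence free jets of unit size at the chosen sites are realized by a smooth field $Z$ supported in these balls, with $\iota_Z\Omega$ exact and $\|Z\|_{C^1}\le Ce^{2\sqrt{n_1}}$. To get $Z$, cut off local primitives. By \eqref{e.decay}, the other sites contribute at most $Ce^{2\sqrt{n_1}-\gamma n_1/2}$ to $\cL_n(Z)$. Fix $n_1$ so large that this is negligible. We obtain a finite dimensional space of fields on which $\cL_n$ has a uniformly bounded right inverse for $n>n_1$.

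This property survives $C^1$-small changes of a basis of that space. Polynomial forms are $C^2$-dense, so we may take the space inside the span of finitely many $Y_i$. The variation of $g$ with respect to $t^b_{j,i}$ corresponds to a field $e^{-j}(Y_i+O(e^{-j}))$, with the error measured in $C^1$. Fix a large $j$. The matrix of derivatives of $(\Phi,\Psi)$ with respect to finitely many of the $t^b_{j,i}$ is then bounded and has a bounded right inverse, uniformly in $n$. By the Cauchy--Binet formula, one of its square submatrices satisfies (ii) for a suitable $\ell$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition \ref{p.trans}]
A dichotomy is determined by its initial projection. By \eqref{e.green} and \eqref{e.response}, all the matrices occurring in (i)--(iii) are $e^{Cn}$-Lipschitz functions of the starting point and the initial projections, where $C$ depends on $S$ but not on $m$, $\eps$ or $\ell$. Hence there is $K_5=K_5(S,\gamma,\theta)$ such that, for large $n$, a tuple which is $\ell$-critical at $V$ is $2\ell$-critical at every point of $\Gr_{d_2}(TM)$ within $e^{-K_5n}$ of $V$.

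Choose $m$ with $m\gamma/(3d)>K_5\dim\Gr_{d_2}(TM)+2$, and then choose $\eps$ by Lemma \ref{l.unlikely}. By Markov's inequality, the probability that the proportion of $2\ell$-critical tuples exceeds $e^{-n}$ at some point of an $e^{-K_5n}$-net is $O(e^{-n})$. So almost surely, for each of the countably many choices of $S,\gamma,\theta,d_1,d_2$ and $\ell$,
\begin{equation}\label{e.none}
\sup_V\ \PP^{\otimes m}\bigl(\text{the tuple of length $n$ is $\ell$-critical at }V\bigr)\longrightarrow0 .
\end{equation}

Fix a pair satisfying \eqref{e.none} and Proposition \ref{p.girth}. Let $\nu$ be an ergodic $\mu_S$-stationary measure with $d_1\ge1$ positive exponents, and let $d_2$ satisfy $\lambda_{d_2}>\lambda_{d_2+1}$. Choose $\gamma<\lambda_{d_1}$ and $\theta$ with $[\theta,\theta+\gamma]\subset(\lambda_{d_2+1},\lambda_{d_2})$. By the Oseledets theorem and Lyapunov regularity \cite{Ar}, for $\nu$-almost every $x$, almost every word satisfies (i) for some $\ell$ and all $n$. Here $\ker\pi'_0$ is the space $E(\omega,x)$ of vectors with exponent at most $\lambda_{d_2+1}$.

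Fix such an $x$ and any $V\in\Gr_{d_2}(T_xM)$. Suppose that $V\cap E(\omega,x)\ne0$ for a set of words of positive measure. These words satisfy (iii). By Lemma \ref{l.response}, there is an $\ell$ for which a set of tuples of positive measure is $\ell$-critical at $V$ for all large $n$. This contradicts \eqref{e.none}.

A plane of any dimension contains, or is contained in, a plane of dimension $d_2$. So for $\nu$-almost every $x$, every $V\in\Gr_k(T_xM)$ is in general position with respect to the Oseledets filtration of almost every word. For such words $\frac1n\log J(f^n_\omega,V)\to\lambda_1+\dots+\lambda_k$. Integrating with respect to $\PP\otimes\hnu$ gives the formula for $\cJ_S(\hnu)$. The sum is positive because the exponents add up to zero and do not all vanish.
\end{proof}

\section{Expansion, ergodicity and equidistribution}

\subsection{The proofs of Theorems \ref{t.main} and \ref{t.as}}

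\begin{proof}[Proof of Theorem \ref{t.as}]
Take a pair satisfying Propositions \ref{p.ac} and \ref{p.trans}, and let $S$ be $\{a,b\}$ or its inverse. By Lemma \ref{l.crit} and Proposition \ref{p.trans}, it suffices to show that every ergodic $\mu_S$-stationary measure $\nu$ has a positive exponent.

Suppose that the exponents of $\nu$ vanish. By Lemma \ref{l.ip}, $\nu$ is invariant and has a singular invariant lift $\hnu$ to a model bundle $B$. By Proposition \ref{p.ac}, there is $R$ for which $\nu$ has a positive exponent for $\mu_{S_R}$. It then also has one for $\mu_{S_R^{-1}}$, whose exponents are the negatives of those for $\mu_{S_R}$.

If $B$ is the bundle of conformal structures, then by the proof of Lemma \ref{l.ip} the derivative cocycle preserves a measurable Riemannian metric. Poincar\'e recurrence then forces the exponents for $\mu_{S_R}$ to vanish, a contradiction.

If $B=\Gr_k(TM)$, then Proposition \ref{p.trans} gives $\cJ_{S_R}(\hnu)>0$ and $\cJ_{S_R^{-1}}(\hnu)>0$. But invariance of $\hnu$ and the identity $J(h^{-1},Dh\,V)=J(h,V)^{-1}$ show that these two numbers add up to zero. This is again a contradiction.
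\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
By compactness of the Grassmannian bundles, total expansion is a $C^1$-open condition. Given $(f_0,g_0)$, Theorem \ref{t.as} provides a totally expanding pair of the form \eqref{e.pert} for every large $j_0$. As $j_0\to\infty$, these pairs converge to $(f_0,g_0)$ uniformly on a complex neighborhood of $M$.
\end{proof}

\subsection{The proofs of Corollaries \ref{c.erg} and \ref{c.surf}}

Under the hypothesis of the next lemma, volume has finitely many ergodic components by \cite{DD}. Ergodicity is proved in \cite{DDZ} under a stronger gap hypothesis. We give a direct argument, which is a version of the radial estimates of microlocal analysis \cite[Appendix E]{DZ}.

\begin{lem}\label{l.erg}
Let $\mu$ be a finitely supported measure on $\Diff^\infty_{\vol}(M)$ which is expanding on average in dimension $d-1$. Then $\vol$ is ergodic for $\mu$.
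\end{lem}

\begin{proof}
Let $\widetilde h$ be the cotangent lift of $h$. For a metric with volume form $\Omega$ we have $|\widetilde h\xi|/|\xi|=J(h,\ker\xi)$. After replacing $\mu$ by a power, there are $c,\eps>0$ such that
\[
\int\eps^{-1}\Bigl(1-\bigl(|\widetilde h\xi|/|\xi|\bigr)^{-\eps}\Bigr)\,d\mu(h)\ge c\qquad\text{for all }\xi\ne0 .
\]
For $T\ge1$, put
\[
b_T(r)=\frac T\eps\bigl(1-(1+r/T)^{-\eps}\bigr),\qquad w_T(r)=rb_T'(r)=r(1+r/T)^{-1-\eps}.
\]
Since $r^\eps w_T(r)$ is increasing, $b_T(sr)-b_T(r)\ge\eps^{-1}(1-s^{-\eps})w_T(r)$ for all $s>0$. Regard $b_T$ and $w_T$ as functions of $|\xi|$, cut off near the zero section. For $|\xi|$ larger than a constant independent of $T$, we get
\[
\int b_T\circ\widetilde h\,d\mu(h)-b_T\ge c\,w_T .
\]
Each of these symbols has order $0$, and together they are bounded in the class of symbols of order $1$.

Let $u$ be the indicator function of an invariant set. By the change of variables formula for pseudodifferential operators, $\langle\mathrm{Op}(b_T\circ\widetilde h-b_T)u,u\rangle$ is bounded uniformly in $T$, for each $h$ in the support of $\mu$. By the sharp G\aa rding inequality, $\mathrm{Re}\langle\mathrm{Op}(w_T)u,u\rangle$ is bounded above. Hence $\|\mathrm{Op}(w_T^{1/2})u\|_{L^2}$ is bounded. Letting $T\to\infty$ gives $u\in H^{1/2}(M)$. An integer valued $H^{1/2}$ function on a connected manifold is constant \cite{Br}.
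\end{proof}

\begin{proof}[Proof of Corollary \ref{c.erg}]
By Theorem \ref{t.main} and $C^1$-openness, it suffices to treat a totally expanding smooth pair. Let $\mu=\frac12(\delta_f+\delta_g)$. Lemma \ref{l.erg} shows that volume is ergodic for every convolution power of $\mu$. Both $\mu$ and its image under inversion expand hyperplanes on average, that is, they are coexpanding on average in the sense of \cite{DD}. For such a measure the averaging operator has essential spectral radius less than $1$ on $L^2$, and it has a spectral gap when all powers of $\mu$ are ergodic \cite[Theorem 7.1 and \S7.4]{DD}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.surf}]
The stabilizer of a point with finite orbit has finite index in $F$, so it is not abelian. By Proposition \ref{p.girth}, there is almost surely no finite orbit. On a surface, if a finitely supported conservative measure $\mu$ and its image under inversion are both expanding on average, then $\mu^{*n}*\delta_x\to\vol$ for every $x$ with infinite orbit \cite[Theorem 1.1]{BZ}. Theorem \ref{t.as} provides this hypothesis.
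\end{proof}

\end{document}
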